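\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathbf m}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Dim}{\operatorname{Dim}}

\begin{document}

\title[A factor determined by its $L_p$-spaces]{A $II_1$ factor determined by the Banach space structure of its $L_p$-spaces}
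\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $II_1$ factor $\cM$ with separable predual such that, for every $1<p<\infty$, $p\ne2$, any factor whose $L_p$-space is Banach isomorphic to $L_p(\cM)$ is $*$-isomorphic to $\cM$. The algebra of all bounded operators on $L_p(\cM)$ carries a trace, which gives complemented subspaces a real-valued dimension and distinguishes all amplifications of $\cM$. In particular, $L_p(\cM)$ is isomorphic neither to its square nor to any symmetric space over a properly infinite algebra. Thus the noncommutative Johnson--Maurey--Schechtman--Tzafriri theorem, proved for the hyperfinite factor by Huang, Sukochev and Zanin, fails for general $II_1$ factors.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following question.

\begin{quest}\label{q}
Let $\cM$ be a $II_1$ factor and let $1<p<\infty$, $p\neq2$. Must $L_p(\cM)$ be isomorphic to a symmetric space over $\cM\bar\otimes\cL(H)$? Or can this Banach space distinguish $\cM$ from its amplifications $\cM^t$, or even from all other factors?
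\end{quest}

The \emph{isometric} class of $L_p(\cM)$ determines $\cM$ up to Jordan isomorphism \cite{Y}. The isomorphic class is much coarser: infinite-dimensional hyperfinite semifinite algebras with separable predual give only thirteen spaces \cite{HRS}. Recent work shows that it separates type $III$ algebras from semifinite ones \cite{HS} and detects injectivity \cite{GH}. The hyperfinite type $III$ case is classified in \cite{GHZ}. None of these invariants distinguishes a $II_1$ factor from its amplifications.

The first half of Question \ref{q} has a commutative origin. Mityagin \cite{Mit} asked whether a symmetric space on $(0,1)$ other than $L_p$ can be isomorphic to one on $(0,\infty)$. Johnson, Maurey, Schechtman and Tzafriri \cite{JMST} proved that $E(0,1)\approx Z_E^2(0,\infty)$ when $E$ has nontrivial Boyd indices. Here $\approx$ denotes Banach isomorphism, and $Z_E^2$ measures the decreasing rearrangement in $E$ on $(0,1)$ and in $L_2$ on $(1,\infty)$. Huang, Sukochev and Zanin obtained the analogue for the hyperfinite $II_1$ factor $\cR$.

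\begin{thm}[\cite{HSZ}]\label{hsz}
Let $E(0,1)$ be a symmetric space which is separable or has the Fatou property. If $E$ and $E^\times$ have the Kruglov property, then $E(\cR)\approx Z_E^2(\cR\bar\otimes\cL(H))$.
\end{thm}

This applies to $E=L_p$, $1<p<\infty$. Our main result shows that other factors behave in the opposite way.

\begin{thm}\label{main}
There is a $II_1$ factor $\cM$ with separable predual such that the following hold for all $1<p<\infty$, $p\ne2$, and all $s,t>0$.
\begin{enumerate}
\item $L_p(\cM^s)$ is isomorphic to a complemented subspace of $L_p(\cM^t)$ if and only if $s\le t$.
\item $L_p(\cM)\oplus L_p(\cM)$ is not isomorphic to a complemented subspace of $L_p(\cM)$. No symmetric space over a properly infinite semifinite von Neumann algebra is isomorphic to $L_p(\cM)$.
\item If $\cN$ is any factor and $L_p(\cN)\approx L_p(\cM^t)$, then $\cN$ is $*$-isomorphic to $\cM^t$.
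\end{enumerate}
\end{thm}

We assume neither complete boundedness nor any bound on the distortion. Reflexive spaces not isomorphic to their squares go back to Figiel \cite{Fig}. We know of no earlier infinite-dimensional reflexive example among noncommutative $L_p$-spaces.

Theorem \ref{main} rests on the following result. We write $\ell_ax=ax$ and $r_ax=xa$.

\begin{thm}\label{trace}
For the same $\cM$ and $p$, there is a linear functional $\phi$ of norm one on the algebra $\cL(L_p(\cM))$ of all bounded operators such that
\[
\phi(SS')=\phi(S'S),\qquad \phi(\ell_ar_b)=\tau(a)\tau(b)\quad(a,b\in\cM),
\]
and $\sum_i\phi(P_{ii})\ge0$ for every bounded projection $P=[P_{ij}]$ on $L_p(\cM)^n$.
\end{thm}

The factor is a twisted group algebra with a generically chosen cocycle, and $\phi(S)$ is an average of the diagonal entries of $S$ in the group basis. The proof has three steps.
\begin{itemize}
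\item We construct translation invariant averages, both of these entries and of a Hilbertian seminorm of $S$. Operators thereby become vectors in a Hilbert bimodule.
\item We show that every $\cM$-bimodule which is finite on one side is a sum of bimodules given by automorphisms.
\item We show that boundedness on $L_p$, $p<2$, forces the relevant vectors into such bimodules.
\end{itemize}

The first step builds on the Heisenberg group estimates of Lafforgue and de la Salle \cite{LdS} and on Oppenheim's products of averages over root subgroups \cite{Opp}. Its closest predecessor is de Laat's work on $C^*_\lambda(SL_3(\Z))$ \cite{dL}, where diagonal tensors are estimated by quadratic sums on abelian cosets. The second step uses Popa's intertwining theorem and the separability argument of Connes \cite{C} (see also \cite{NPS,Oz}). The third is in the spirit of Kalton's atomic part of an operator \cite{Kal}.

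\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces and bimodules}

Until the proofs of Theorems \ref{main} and \ref{trace}, we assume that $1<p<2$. We write $p'$ for the conjugate exponent and fix a free ultrafilter $\omega$ on $\mathbb N$. Tracial states are denoted by $\tau$. Adjoints of operators refer to the pairing $\langle x,y\rangle=\tau(y^*x)$. Recall that $\cN^t=eM_n(\cN)e$, where $e$ is a projection with $(\Tr\otimes\tau)(e)=t$.

\begin{lem}\label{cut}
Let $S:H\to L_p(\cN)$ be bounded, where $H$ is a Hilbert space and $\cN$ is a $II_1$ factor. There are projections $q_\delta\in\cN$, $\delta>0$, with $\tau(q_\delta)\le\delta$, such that $S_\delta=q_\delta^\perp S(\cdot)q_\delta^\perp$ satisfies
\[
\|S_\delta\|_{H\to L_2}\le C\delta^{\frac12-\frac1p}\|S\|,\qquad \lim_{\delta\to0}\|S-S_\delta\|_{H\to L_p}=0 .
\]
\end{lem}

\begin{proof}
By the little Grothendieck theorem of Lust-Piquard and Xu \cite{LPX}, there is $d\ge0$ with $\|d\|_{p/(2-p)}\le1$ and
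\[
\|S^*y\|^2\le C\|S\|^2\,\tau\big(d(y^*y+yy^*)\big),\qquad y\in L_{p'}(\cN).
\]
Put $q_\delta=1_{(\delta^{1-2/p},\infty)}(d)$. Applying the inequality to $q_\delta^\perp yq_\delta^\perp$ gives the first assertion. For the second, apply it to $y-q_\delta^\perp yq_\delta^\perp$, whose left and right supports have trace at most $2\delta$. Then use that $\|ede\|_{p/(2-p)}\to0$ as $\tau(e)\to0$, for projections $e$.
\end{proof}

A Hilbert $\cP$-$\cN$-bimodule is \emph{finite over $\cN$} if its Murray--von Neumann dimension over $\cN$ is finite. If $\cN$ is a $II_1$ factor, such a bimodule has the form $\theta(1)L_2(\cN)^n$ for a homomorphism $\theta:\cP\to M_n(\cN)$. Homomorphisms of von Neumann algebras are normal and $*$-preserving, but need not be unital. We freely exchange left and right by passing to conjugate bimodules.

We use Popa's intertwining theorem in the following form; see \cite[Theorem 2.1 and Corollary 2.3]{P06} and \cite[Appendix C]{V}.

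\begin{thm}\label{popa}
Let $\cQ\subset\cN$ be finite von Neumann algebras with trace-preserving expectation $\mathsf E$, and let $\theta:\cP\to M_n(\cN)$ be a homomorphism. Suppose that $\|(\mathrm{id}\otimes\mathsf E)\theta(u)\|_2$ is bounded away from zero on a group of unitaries generating $\cP$. Then there are a homomorphism $\theta_0:\cP\to M_{n'}(\cQ)$ and a nonzero partial isometry $U\in\theta(1)M_{n,n'}(\cN)$ with $\theta(a)U=U\theta_0(a)$ for all $a\in\cP$.
\end{thm}

\subsection{A ring of band matrices}

Fix a point $(\mathsf f_i)_{i\in\Z}\in\{0,1\}^{\Z}$ of the Fibonacci subshift. There is a constant $C$ such that it has at most $Cd$ subwords of length $d$, and the gaps between consecutive occurrences of each of them lie in $[d/C,Cd]$; see \cite{DHS}.

Let $A_d$ consist of the $\Z\times\Z$ matrices $a$ over $\F_2$ such that $a_{i,i+j}$ vanishes for $|j|>d$ and depends only on $j$ and on $\mathsf f_{i-d},\dots,\mathsf f_{i+d}$. Then $A_dA_{d'}\subset A_{d+d'}$, so $A=\bigcup_dA_d$ is a ring. Put
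\[
\Sigma=\{1,\mathsf s,\mathsf s^{-1},\mathsf f,1+\mathsf f\},
\]
where $\mathsf s$ is the shift and $\mathsf f=\operatorname{diag}(\mathsf f_i)$. The space $A_d$ is spanned by $O(d^2)$ products, each of $O(d)$ elements of $\Sigma$.

Cut $\Z$ into intervals at the occurrences of one subword of length $\lceil Ck\rceil$. Let $F_k$ consist of the block diagonal matrices whose blocks of equal size coincide. Then $F_k\subset A_{O(k)}$ is a unital subring, and it is a direct sum of matrix algebras over $\F_2$ of sizes at least $k$.

Put $B=M_3(A)$. Let $\Lambda\subset B^\times$ be the group generated by the elementary matrices $E_{ij}(a)$, $a\in A$, $i\neq j$. Its additive span is $B$. Nonzero $F_k$-modules have dimension at least $k$, so
\begin{equation}\label{nofinite}
\text{every nonzero left or right module over $A$ or $B$ is infinite.}
\end{equation}
In particular, an element of a $B$-module with finite $\Lambda$-orbit is zero. The next lemma is proved in Appendix \ref{app}.

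\begin{lem}\label{ring}
If $w,w'\in B$ and $w'w=1$, then $ww'=1$. The subgroup $\Lambda$ is normal in $B^\times$, and $B^\times/\Lambda$ is torsion free.
\end{lem}

\subsection{The twisted group algebras}\label{S:groups}

Let $V_m=(B\oplus B)^m$ and $V=\bigcup_mV_m$. We write $v=(x_j,y_j)_j$ and let $w\in B^\times$ act by $wv=(wx_j,y_jw^{-1})_j$. Put
\[
G_m=V_m\rtimes\Lambda,\qquad G=G_\infty=V\rtimes\Lambda .
\]

For finite $m$ we single out $3+6m$ homomorphisms $\iota_\alpha:(A,+)\to G_m$. They are $E_{12}$, $E_{23}$, $E_{31}$, the maps placing $a$ in one entry of the first row of one $x_j$, and the maps placing $a$ in one entry of the first column of one $y_j$. Any two of them either commute or, in a suitable order, satisfy
\begin{equation}\label{heis}
[\iota_\alpha(a),\iota_\beta(b)]=\iota_{\alpha\beta}(ab),
\end{equation}
where $\iota_{\alpha\beta}$ is a homomorphism commuting with both.

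The finite set $\bigcup_\alpha\iota_\alpha(\Sigma)$ generates $G_m$, and the elements of $\iota_\alpha(A_d)$ have word length $O(d^4)$. Indeed, $E_{ij}(ab)=[E_{il}(a),E_{lj}(b)]$ for distinct $i,j,l$. Repeated halving shows that $E_{ij}(a)$ has length $O(d^2)$ if $a$ is a product of $O(d)$ elements of $\Sigma$. Each remaining $\iota_\alpha(a)$ is the commutator of some $E_{ij}(a)$ with a fixed element.

Let $\chi=(\chi_{ij})_{i,j\ge1}$ be a family of characters of $(B,+)$. The formula
\[
c(v,v')=\prod_{i,j}\chi_{ij}(y_ix_j')\in\{\pm1\}
\]
defines a $B^\times$-invariant bicharacter of $V$. Let $\cM=\cM_\infty$ be the twisted group von Neumann algebra of $G$, with canonical unitaries satisfying
\[
u_{(v,g)}u_{(v',g')}=c(v,gv')\,u_{(v+gv',gg')}.
\]
The subalgebra $\cM_m$ generated by $G_m$ depends only on $(\chi_{ij})_{i,j\le m}$. For $v,v'\in V$ we have
\[
u_vu_{v'}=\{v,v'\}u_{v'}u_v,\qquad\text{where } \{v,v'\}=\prod_{i,j}\chi_{ij}(y_ix'_j+y_i'x_j).
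\]
The cocycle is trivial on the group generated by any pair in \eqref{heis}.

For $w\in B^\times$, the map $\beta_w(u_{(v,g)})=u_{(wv,wgw^{-1})}$ is an automorphism of $\cM$. It equals $\operatorname{Ad}u_w$ if $w\in\Lambda$. Since $c$ is real, $Ju_g=u_g^*$ extends to a linear anti-automorphism of $\cM$. Let $\cE$ be the $*$-algebra of operators generated by $J$, all $\beta_w$, and all $\ell_a,r_a$ with $a\in\cM$.

We shall choose $\chi$ so that
\begin{equation}\label{G1}
\text{for every nonzero $v\in V$, the character $\{v,\cdot\}$ is nontrivial on $V_1$.}
\end{equation}
For a fixed $v$, failure of \eqref{G1} prescribes one $\chi_{ij}$, in terms of finitely many others, on a nonzero one-sided ideal. By \eqref{nofinite}, this event is null for the product Haar measure. In the next two lemmas we assume \eqref{G1}.

\begin{lem}\label{eigen}
Let $0\ne b\in L_1(\cM)$, $w\in B^\times$ and $\psi\in\widehat{V_1}$ satisfy $u_tb=\psi(t)b\beta_w(u_t)$ for all $t\in V_1$. Then $w\in\Lambda$, $\psi=\{v,\cdot\}$ for a unique $v\in V$, and $b\in\mathbb Cu_vu_w^*$. In particular, all $\cM_m$ are $II_1$ factors.
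\end{lem}

\begin{proof}
We have $u_tu_{(v,g)}u_{wt}^*=\pm u_{(v+t+gwt,g)}$. If $gw\ne1$, then $t+gwt$ takes infinitely many values by \eqref{nofinite}. Fourier coefficients vanish at infinity, so those of $b$ are supported on $g=w^{-1}$. There the sign is $\{v,t\}$, and \eqref{G1} applies.
\end{proof}

\begin{lem}\label{central}
Let $1\le m\le\infty$, and let $K$ be an $\cM_m$-$\cM$-bimodule which is finite over $\cM$.
\begin{enumerate}
\item If $u_t\xi=\xi u_t$ for all $t\in V_1$, then $a\xi=\xi a$ for all $a\in\cM_m$.
\item If the action $\xi\mapsto u_t\xi u_t^*$ of $V_1$ has an eigenvector, then it has a nonzero invariant vector.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi,\xi'$ be eigenvectors with eigenvalues $\psi,\psi'$, written as columns over $L_2(\cM)$. By Lemma \ref{eigen}, $\xi^*\xi'$ is scalar if $\psi=\psi'$, and it vanishes if $\psi\psi'\notin\{V,\cdot\}$. Since $K$ is finite over $\cM$, the eigenspaces are finite-dimensional, and the eigenvalues fall into finitely many classes in $\widehat{V_1}/\{V,\cdot\}$.

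These classes are permuted by $\Lambda$, and the quotient is the direct sum of a left and a right $B$-module. By \eqref{nofinite}, every eigenvalue therefore equals some $\{v,\cdot\}$. Then $\xi u_v$ is invariant, which proves (2).

Since $V_1$ is normal, conjugation defines a finite-dimensional unitary representation of $G_m$ on the $V_1$-invariant vectors. The set of $a\in A$ for which $E_{ij}(a)$ acts trivially is an ideal independent of $i,j$. It has finite index, because $E_{ij}(A)$ is abelian of exponent two. By \eqref{nofinite} it equals $A$. As $\Lambda$ normally generates $G_m$, (1) follows.
\end{proof}

\section{Main results}

We begin with the invariant averages. For a finitely supported function $\mu$ on $G$, put
\[
\|\mu\|_{(p)}=\sup\Big\{\Big|\sum_g\mu(g)\langle Su_g,u_g\rangle\Big|:\ S\in\cL(L_p(\cM)),\ \|S\|\le1\Big\}.
\]
This norm is invariant under left and right translations.

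For a $II_1$ factor $\cN$, let $\cO(\cN)$ be the space of bounded operators $L_p(\cM)\to L_p(\cN)$ which also map $L_2(\cM)$ boundedly into $L_2(\cN)$. Let $(\mu_k)$ be a sequence of finitely supported probability measures on $G$. An operator $S\in\cO(\cN)$ gives a bounded sequence
\[
x_k=(Su_g)_g\in L_2\big(L_\infty(G,\mu_k)\bar\otimes\cN\big).
\]
In the Hilbert ultraproduct of these spaces, let $\mathcal U$ be the closure of the sequences bounded in operator norm. It contains all sequences bounded in $L_{p'}$. Define $|S|_{(\mu_k)}$ to be the norm of the orthogonal projection of $x=(x_k)$ onto $\mathcal U$. This is a Hilbertian seminorm, and $|S|_{(\mu_k)}\le\sup_g\|Su_g\|_2$.

Let $x^R=(x_k1_{[0,R]}(|x_k|))$. The difference $x-x^R$ is orthogonal to $x^R$, and its terms have $L_1$-norm $O(1/R)$. Hence $|S|_{(\mu_k)}=\lim_{R\to\infty}\|x^R\|$. In particular, the seminorm depends only on the distributions of the $|x_k|$.

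Fix an integer $N>8/(2-p)$, and put $D_k=2^{\lfloor k/2N\rfloor}$ for $k\ge2N$. Consider a random quadruple $(g,H,\mu,g')$ with finitely many values, where
\begin{itemize}
\item $g,g'\in G$, and $H$ is a finite abelian subgroup on which the cocycle is trivial;
\item $\mu$ is a probability measure on $H$ with $\mu\le D_k\m_H$, where $\m_H$ is the uniform measure;
\item $\hat\mu(\gamma)=\sum_h\mu(h)\gamma(h)$ satisfies $|\hat\mu(\gamma)|\le D_k^{-N}$ for all characters $\gamma\ne1$.
\end{itemize}
We say that $\mathbb E[\delta_g*\mu*\delta_{g'}]$ and $\mathbb E[\delta_g*\m_H*\delta_{g'}]$ \emph{differ by a $k$-move}. Moves in the same direction can be averaged, and a move can be convolved on either side with a finitely supported probability measure.

\begin{lem}\label{move}
Suppose that $\mu_k$ and $\mu_k'$ differ by a $k$-move for every $k$. Then
\[
\|\mu_k-\mu_k'\|_{(p)}\le D_k^{-1/p'},\qquad |S|_{(\mu_k)}=|S|_{(\mu_k')}\quad\text{for all } S\in\cO(\cN).
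\]
\end{lem}

\begin{proof}
Fix $k$ and a value of the quadruple, and write $D=D_k$, $\m=\m_H$. We have $u_h=\sum_\gamma\gamma(h)e_\gamma$ for $h\in H$, with orthogonal projections $e_\gamma$ of trace $1/|H|$. For linear maps $T,T'$ defined on their span, put $\langle T,T'\rangle_\mu=\sum_h\mu(h)\langle Tu_h,T'u_h\rangle$. Then $\|T\|_\m^2=\sum_\gamma\|Te_\gamma\|_2^2$, and
\begin{equation}\label{fourier}
\langle T,T'\rangle_\mu-\langle T,T'\rangle_\m=\sum_{\gamma\ne\gamma'}\hat\mu(\gamma\overline{\gamma'})\langle Te_\gamma,T'e_{\gamma'}\rangle .
\end{equation}

Take for $T$ a contraction of $L_p(\cM)$ and let $T'=\mathrm{id}$. By H\"older's inequality and $\sum_\gamma|\hat\mu(\gamma)|^2\le D$, the right side has modulus at most
\[
\Big(\sum_{\gamma\ne1}|\hat\mu(\gamma)|^{p'}\Big)^{1/p'}\le D^{(1-N(p'-2))/p'}\le D^{-1/p'}.
\]
Translation invariance and convexity give the first assertion.

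Formula \eqref{fourier} also yields
\begin{equation}\label{regular}
\big|\|T\|_\mu^2-\|T\|_\m^2\big|\le D^{-N}\|T\|_{L_1\to L_1}\|T\|_{L_\infty\to L_\infty},
\end{equation}
because $\sum_{\gamma'}|\langle Te_\gamma,Te_{\gamma'}\rangle|\le\|Te_\gamma\|_1\|T\|_{L_\infty\to L_\infty}$.

Now let $S\in\cO(\cN)$ be contractive on $L_p$ and on $L_2$. Put $T=S(u_g\,\cdot\,u_{g'})$ and $y_\gamma=Te_\gamma$, so that $\|y_\gamma\|_p^p\le1/|H|$. For $0<t<1$ let $y_\gamma^t=y_\gamma1_{(t,\infty)}(|y_\gamma|)$. Then
\[
\|y_\gamma^t\|_1\le\frac1{t|H|},\qquad \sum_\gamma\|y_\gamma-y^t_\gamma\|_2^2\le t^{2-p}.
\]
Thus $a_t=\sum_\gamma(|y_\gamma^t|+|(y_\gamma^t)^*|)$ has trace at most $2/t$.

Fix $0<\delta<1$, put $\varepsilon=D^{-2/(2-p)}$, and let $k$ be so large that $\varepsilon<\delta$. The projection
\[
q=1_{[0,\varepsilon^{-2}]}(a_\varepsilon)\wedge1_{[0,\delta^{-2}]}(a_\delta)
\]
satisfies $\tau(q^\perp)\le4\delta$. For $t\in\{\varepsilon,\delta\}$ define $T_te_\gamma=qy_\gamma^tq$. Then $\|T_t\|_{L_1\to L_1}\le t^{-1}$. Polar decomposition and the Cauchy--Schwarz inequality give $\|T_t\|_{L_\infty\to L_\infty}\le\|qa_tq\|_\infty\le t^{-2}$.

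Let $\nu$ be either $\mu$ or $\m$. Using first $\mu\le D\m$ and then \eqref{regular}, we get
\[
\|qT(\cdot)q-T_\varepsilon\|_\nu^2\le D\varepsilon^{2-p}=D^{-1},\qquad
\|T_\varepsilon-T_\delta\|_\nu^2\le\delta^{2-p}+4\varepsilon^{-4}D^{-N}.
\]
By the choice of $N$, uniformly in the quadruple,
\begin{equation}\label{approx}
\|qT(\cdot)q-T_\delta\|_\nu\le\delta^{1-p/2}+o(1),\qquad k\to\infty .
\end{equation}
By \eqref{regular}, the number $c_\delta=\lim_{k\to\omega}(\mathbb E\|T_\delta\|_\nu^2)^{1/2}$ is the same for both choices of $\nu$.

Let $|S|$ be the seminorm corresponding to $\nu$. It can be computed from the random element $Tu_h$, where $h$ has law $\nu$ given the quadruple. The elements $T_\delta u_h$ are uniformly bounded, and $\langle T,T_\delta\rangle_\nu=\langle qT(\cdot)q,T_\delta\rangle_\nu$. Testing against them and using \eqref{approx} gives $|S|\ge c_\delta-\delta^{1-p/2}$.

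On the other hand, $\lim_{k\to\omega}\mathbb E\|Tu_h-T_\delta u_h\|_1\le4\delta^{1/2}+\delta^{1-p/2}$. Testing against any sequence bounded in operator norm gives $|S|\le\liminf_{\delta\to0}c_\delta$. Hence $|S|=\lim_{\delta\to0}c_\delta$ for both choices of $\nu$.
\end{proof}

Let $W_k$ be the span of $F_k\Sigma F_k$, so that $\Sigma\subset W_k\subset A_{O(k)}$. For finite $m$, let $\m_\alpha$ be the uniform measure on $\iota_\alpha(W_k)$. Define $\mu_{m,k}$ to be the convolution of these $3+6m$ measures in a fixed order.

\begin{prop}\label{mean}
For $g\in G_m$, both $\delta_g*\mu_{m,k}$ and $\mu_{m,k}*\delta_g$ are joined to $\mu_{m,k}$ by $O(|g|)$ $k$-moves, uniformly in $k$, where $|g|$ is the word length. The sequence $(\mu_{m,k})_k$ is Cauchy for $\|\cdot\|_{(p)}$.
\end{prop}

\begin{proof}
We first join $\m_\alpha*\m_\beta$ to $\m_\beta*\m_\alpha$ by a bounded number of moves. We may assume \eqref{heis}. Write $D=D_k$.

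Embed $M_{2N}(\F_D)$ diagonally, not necessarily unitally, in $F_k$, so that its matrix unit $e_{11}$ has rank $\lfloor k/2N\rfloor$ in every summand. Each simple right $F_k$-module occurs in $e_{11}F_k$ with this multiplicity. It occurs in $W_k$ with multiplicity at most $\dim W_k/k=O(k)$. Hence $W_k$ is a quotient of $(e_{11}F_k)^L$, with $L$ independent of $k$. It follows that every element of $\operatorname{span}W_kW_k$ is a sum of $L$ elements $ae_{11}b$ with $a,b\in W_k$.

Fix such $a,b$. For $\xi\in\F_D^{2N}$, with indices read modulo $2N$, put
\[
x(\xi)=a\sum_i\xi_ie_{1i},\qquad y(\xi)=\sum_i\xi_{i+N}e_{i1}b,\qquad Q(\xi)=\sum_{i=1}^N\xi_i\xi_{i+N}.
\]
Then $x(\xi),y(\xi)\in W_k$, and $x(\xi)y(\xi')=a\big(Q(\xi+\xi')+Q(\xi)+Q(\xi')\big)e_{11}b$. Consequently $\iota_\alpha(x(\xi))$ commutes with $\iota_\beta(y(\xi))$, and
\[
(\xi,\zeta)\longmapsto\iota_\alpha(x(\xi))\,\iota_\beta(y(\xi))\,\iota_{\alpha\beta}\big(a(\zeta+Q(\xi))e_{11}b\big)
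\]
is a homomorphism on the additive group $\F_D^{2N}\oplus\F_D$.

Let $H$ be its image, and let $\mu$ be the image of the uniform measure on the graph $\zeta=Q(\xi)$. Then $\mu\le D\m_H$. Summing first over $\xi_1,\dots,\xi_N$ shows that the nontrivial Fourier coefficients of $\mu$ have modulus $0$ or $D^{-N}$. The element $z=\iota_{\alpha\beta}(ae_{11}b)$ lies in $H$. Thus two moves give
\[
\m_\alpha*\m_\beta=\m_\alpha*\mu*\m_\beta\ \longrightarrow\ \m_\alpha*\m_H*\m_\beta\ \longrightarrow\ \m_\alpha*\delta_z*\mu*\m_\beta=\delta_z*\m_\alpha*\m_\beta .
\]

Therefore $2L$ moves produce the translate by any element of $Z=\iota_{\alpha\beta}(\operatorname{span}W_kW_k)$. Averaging these moves, we reach $\m_Z*\m_\alpha*\m_\beta$. The same argument joins $\m_\beta*\m_\alpha$ to $\m_Z*\m_\beta*\m_\alpha$, which is the same measure.

We can now bring any $\m_\alpha$ to either end of $\mu_{m,k}$, where it absorbs $\iota_\alpha(\Sigma)$. This proves the first assertion for generators, and hence in general.

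The support of $\mu_{m,k}$ consists of words of length $O(k^4)$. By Lemma \ref{move}, $\mu_{m,k+1}*\mu_{m,k}$ is within $O(k^4D_k^{-1/p'})$ of both $\mu_{m,k}$ and $\mu_{m,k+1}$. These bounds are summable.
\end{proof}

\begin{cor}\label{T}
Uniformly over unitary representations $\pi$ of $G_1$, the operators $\pi(\mu_{1,k})$ converge in norm to the projection onto the invariant vectors. In particular, $G_1$ has property $(T)$.
\end{cor}

\begin{proof}
A coefficient of $\pi$ at unit vectors is a contractive Fourier multiplier of $\cM_1$, by Fell's absorption principle. By duality and interpolation it is contractive on $L_p(\cM_1)$. Composing with the expectation onto $\cM_1$ gives $\|\pi(\mu)\|\le\|\mu\|_{(p)}$. Now apply Proposition \ref{mean} and Lemma \ref{move}.
\end{proof}

We next choose $\chi$. Suppose that $(\chi_{ij})_{i,j\le m}$ is given, and consider the following data:
\begin{itemize}
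\item a homomorphism $\theta_0:\cM_1\to M_n(\cM_m)$;
\item two columns $a,b\in\theta_0(1)M_{n,1}(\cM_m)$;
\item an element $f\in V$ supported on the coordinates $j>m$.
\end{itemize}
For $t\in V_1$, let $\Phi_a(t;v,g)$ be the Fourier coefficient of $a^*\theta_0(u_t)a$ at $(v,g)\in G_m$. For any values of the remaining $\chi_{ij}$, the matrix $\zeta=au_fb^*$ satisfies
\begin{equation}\label{F}
F(t):=\langle\theta_0(u_t)\zeta\theta_0(u_t)^*,\zeta\rangle=\sum_{v\in V_m}\ \sum_{g\in\Lambda,\ gf=f}\{f,v\}\,\Phi_a(t;v,g)\overline{\Phi_b(t;v,g)},
\end{equation}
where we use the trace $\Tr\otimes\tau$. Indeed, $u_f^*u_{(v,g)}u_f$ equals $\{f,v\}u_{(v,g)}$ if $gf=f$, and is orthogonal to $\cM_m$ otherwise.

Let $z\in V$ equal $(1,1)$ in coordinate $m+1$ and zero elsewhere. Put
\[
I(\chi)=\operatorname*{Mean}_{t\in V_1}\ \{z,t\}F(t),
\]
the limit of the averages over finite subgroups increasing to $V_1$. This is the squared norm of the projection of $\zeta$ onto the eigenspace with eigenvalue $\{z,\cdot\}$. It is a Borel function of finitely many of the remaining $\chi_{ij}$.

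\begin{lem}\label{generic}
There is a family $\chi$ satisfying \eqref{G1} such that, for all $m$ and all data as above, $I(\chi)\le\operatorname{ess\,sup}I$. The essential supremum is taken over the variables $\chi_{ij}$ with $\max(i,j)>m$.
\end{lem}

\begin{proof}
Let $\theta_0,\theta_0':\cM_1\to M_n(\cM_m)$ be homomorphisms. Apply property $(T)$ to the representation $\xi\mapsto\theta_0(u_g)\xi\theta_0'(u_g)^*$ and the vector $\theta_0(1)\theta_0'(1)$. We find that $\sup_{g\in G_1}\|\theta_0(u_g)-\theta_0'(u_g)\|_2$ is at most a constant times the maximum over a fixed finite set. Therefore the functions $t\mapsto a^*\theta_0(u_t)a$ form a separable subset of $\ell_\infty(V_1;L_2(\cM_m))$.

By \eqref{F}, the functions $I$ form a separable set in the uniform norm. So, once $(\chi_{ij})_{i,j\le m}$ is fixed, it suffices to avoid countably many Borel null sets, each involving finitely many of the remaining variables. Condition \eqref{G1} is of the same kind.

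Choose the variables with $\max(i,j)=m$ for $m=1,2,\dots$ in turn. By Fubini's theorem, we can do so in such a way that every null set listed so far has a null section. Then add the null sets of level $m$ to the list. Each listed set is avoided once all its variables have been chosen.
\end{proof}

From now on $\chi$ is fixed as in Lemma \ref{generic}. The resulting factor $\cM$ does not depend on $p$.

\begin{prop}\label{rigid}
Every $\cM$-$\cM$-bimodule which is finite as a right module is the closed span of subspaces $\xi\cM$, where $a\xi=\xi\beta_w(a)$ for some $w\in B^\times$ and all $a\in\cM$.
\end{prop}

\begin{proof}
It suffices to find one such $\xi\ne0$ in every nonzero bimodule $K=\theta(1)L_2(\cM)^n$.

\emph{Step 1: locating $\theta(\cM_1)$.} Let $\mathsf E_m$ be the entrywise expectation onto $\cM_m$. Let $0\neq e\le\theta(1)$ be a projection commuting with $\theta(\cM_1)$. The positive definite functions $g\mapsto\|\mathsf E_m(\theta(u_g)e)\|_2^2$ on $G_1$ tend pointwise to $\|e\|_2^2$. By property $(T)$ they do so uniformly. Hence Theorem \ref{popa} applies to $\theta(\cdot)e$ and $\cM_m$ for large $m$.

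By exhaustion, finitely many of the resulting partial isometries have orthogonal ranges whose total trace exceeds half the trace of $\theta(1)$. Placing them in a row, we obtain $m$, a homomorphism $\theta_0:\cM_1\to M_{n'}(\cM_m)$ and a partial isometry $U=\theta(1)U$ with
\[
\theta(a)U=U\theta_0(a)\quad(a\in\cM_1),\qquad \|U\|_2^2>\tfrac12\|\theta(1)\|_2^2 .
\]
The element $\mathsf E_m(U^*U)$ commutes with $\theta_0(\cM_1)$. After cutting down $\theta_0$, we may assume that its support is $\theta_0(1)$. Then $U$ is injective on $K_0=\theta_0(1)L_2(\cM_m)^{n'}$.

The trace inequality shows that $X=U^*\theta(u_z)U$ is nonzero. Moreover, $\theta_0(u_t)X\theta_0(u_t)^*=\{z,t\}X$ for $t\in V_1$. The matrices $au_fb^*$ span a dense subspace of $\theta_0(1)L_2(M_{n'}(\cM))\theta_0(1)$. So $I(\chi)>0$ for some $a,b,f$. By Lemma \ref{generic}, $\int I>0$, where we integrate over the variables with $\max(i,j)>m$.

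\emph{Step 2: identifying $\theta_0$ on $V_1$.} Let $(x,y)$ be coordinate $m+1$ of $f$. For $t=(x',y')\in V_1$ we have
\[
\{z,t\}=\chi_{m+1,1}(x')\chi_{1,m+1}(y').
\]
Suppose that $yB\ne B$. By \eqref{nofinite}, the annihilator $(yB)^\perp\subset\widehat B$ is an infinite compact group. Multiplying $\chi_{m+1,1}$ by its elements leaves $F$ unchanged and produces pairwise distinct characters $\{z,\cdot\}$. The spectral measure of $F$ has only countably many atoms. So $I=0$ almost everywhere by Fubini's theorem, a contradiction.

Thus $yB=B$, and similarly $Bx=B$. By Lemma \ref{ring}, $x$ and $y$ are invertible. In particular, only $g=1$ occurs in \eqref{F}.

Integrate $\{z,t\}\{f,v\}$ over $\chi_{m+1,j}$ and $\chi_{j,m+1}$, $j\le m$. The result is zero unless $v$ equals
\[
\kappa t:=(y^{-1}x',y'x^{-1})\in V_1 .
\]
Since $\int I>0$, dominated convergence shows that the averages of $|\Phi_a(t;\kappa t,1)|$ do not tend to zero. Now $\Phi_a(t;\kappa t,1)=\langle\pi(t)a,a\rangle$, where $\pi(t)\xi=\theta_0(u_t)\xi u_{\kappa t}^*$ is a projective representation of $V_1$ on $K_0$. Hence $\pi\otimes\bar\pi$ has a nonzero invariant vector, and $\pi$ has a nonzero finite-dimensional invariant subspace.

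On this subspace, the $\pi(t)$ are eigenvectors for conjugation by $\pi(V_1)$, so only finitely many eigenvalues occur. Thus the commutator bicharacter $\{t,t'\}\{\kappa t,\kappa t'\}$ has a radical of finite index. Put $d=1+x^{-1}y^{-1}$. We obtain $\chi_{11}(y'dx')=1$ for all $x'\in B$ and all $y'$ in a subgroup of finite index. By \eqref{G1}, $y'd=0$ for these $y'$. So $Bd$ is finite, and $d=0$ by \eqref{nofinite}.

Therefore $u_{\kappa t}=\beta_x(u_t)$. It follows that $\pi$ is a genuine representation, and it has an eigenvector $\xi_0$. Twist the right action on $K$ by $\beta_x$. Then $U\xi_0\neq0$ is an eigenvector as in Lemma \ref{central}, and that lemma provides the required $\xi$.
\end{proof}

We turn to operators. For $S\in\cL(L_p(\cM))$, put
\[
\phi_m(S)=\lim_{k\to\infty}\sum_g\mu_{m,k}(g)\langle Su_g,u_g\rangle,\qquad \phi(S)=\phi_\infty(S)=\lim_{m\to\omega}\phi_m(S).
\]
By Proposition \ref{mean}, the first limit is uniform on bounded sets. Also,
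\begin{equation}\label{cont}
|\phi(S'S)|\le\|S'\|\sup_g\|Su_g\|_p .
\end{equation}

\begin{lem}\label{centralizer}
We have $\phi(TS)=\phi(ST)$ for $T\in\cE$ and $S\in\cL(L_p(\cM))$. Moreover, $\phi(\ell_ar_b)=\tau(a)\tau(b)$.
\end{lem}

\begin{proof}
For $T=\ell_{u_g}$ and $T=r_{u_g}$, this is the asymptotic invariance of $\mu_{m,k}$. It extends to all $\ell_a$ and $r_a$ by Kaplansky's theorem, since both sides are bounded by $\|S\|\|a\|_{p'}$.

For $T=\beta_w$ or $T=J$, the functional $S\mapsto\phi_m(T^{-1}ST)$ is defined by another Cauchy, asymptotically bi-invariant sequence $\mu_k'$ on $G_m$. The measures $\mu_i'*\mu_{m,k}$ are jointly Cauchy in $(i,k)$. Their two iterated limits are the limits of $\mu_{m,k}$ and of $\mu_i'$, so these coincide.

Finally, $a\mapsto\phi(\ell_ar_b)$ is a bounded tracial functional on $\cM$ with value $\tau(b)$ at $1$.
\end{proof}

Let $\cN$ be a $II_1$ factor. On $\cO(\cN)$ put $|S|_m=|S|_{(\mu_{m,k})_k}$ and $|S|_\infty=\lim_{m\to\omega}|S|_m$. For $1\le m\le\infty$, let $\cH_m$ be the associated Hilbert space, and let $[S]$ denote the class of $S$. The formulas
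\[
\lambda(a)[S]=[S\ell_a],\quad \rho(a)[S]=[Sr_a],\quad \ell(b)[S]=[\ell_bS],\quad r(b)[S]=[r_bS],
\]
with $a\in\cM_m$ and $b\in\cN$, define four commuting $*$-preserving actions. Here $\rho,\ell$ are left actions and $\lambda,r$ are right actions. For $\ell$ and $r$ this is clear, since $\mathcal U$ is invariant under multiplication by $\cN$. The operators $\lambda(u_g)$ and $\rho(u_g)$ are unitary by Lemma \ref{move} and Proposition \ref{mean}. The bound
\[
|S\ell_a|_m,\ |Sr_a|_m\le\|S\|_{L_2\to L_2}\|a\|_2
\]
shows that they extend to normal actions given by the stated formulas.

Let $\cH_m^\circ$ be the largest subspace on which $\ell$ and $r$ are normal. It is invariant under the four actions, and it equals $\cH_m$ for finite $m$.

Let $S':L_p(\cN)\to L_p(\cM)$ be bounded. The elements $S'^*u_g$ are bounded in $L_{p'}$, so they define a vector of $\mathcal U$. Hence there is $\eta_m(S')\in\cH_m$, of norm at most $\sup_g\|S'^*u_g\|_2$, such that
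\[
\phi_m(S'S)=\langle[S],\eta_m(S')\rangle,\qquad S\in\cO(\cN).
\]
By H\"older's inequality, $\ell(b)\eta_m(S')$ and $r(b)\eta_m(S')$ have norm at most $\|b\|_{2p/(2-p)}\|S'\|$. Thus $\eta_m(S')\in\cH_m^\circ$.

Let $\cH_m(\lambda,\ell)\subset\cH^\circ_m$ be the closed span of the subbimodules for $(\lambda,\ell)$ which are finite over $\cN$. Define $\cH_m(\lambda,r)$, $\cH_m(\rho,\ell)$ and $\cH_m(\rho,r)$ in the same way. Each of these spaces is invariant under its two actions and under their commutant. So the four projections onto them commute with each other and with all four actions.

\begin{lem}\label{atomic}
$\cH_m^\circ=\cH_m(\lambda,\ell)+\cH_m(\lambda,r)=\cH_m(\rho,\ell)+\cH_m(\rho,r)$.
\end{lem}

\begin{proof}
We treat $\lambda$; the other case is symmetric. Let $K$ be the orthogonal complement of the sum in $\cH_m^\circ$, and let $\xi$ be the projection of some $[S]$ onto $K$. It suffices to show that $\xi=0$.

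Fix $R>1$, and let $e\in\cM_m$ be a nonzero projection. The restriction $S:eL_2(\cM)\to L_p(\cN)$ has norm at most $\|S\|\tau(e)^{1/p-1/2}$. Lemma \ref{cut} gives a projection $q$ with $\tau(q)\le R\tau(e)$ and
\[
\|q^\perp S(eu_g)q^\perp\|_2^2\le C^2R^{1-2/p}\|S\|^2\tau(e),\qquad g\in G.
\]
Consequently,
\[
\|\lambda(e)\xi\|^2\le C^2R^{1-2/p}\|S\|^2\tau(e)+\|\ell(q)\lambda(e)\xi\|^2+\|r(q)\lambda(e)\xi\|^2 .
\]
Apply Lemma \ref{pinch} to $\xi\oplus\xi\in K\oplus K$, with the action $\ell\oplus r$ of $\cN\oplus\cN^{\rm op}$. It gives a partition of unity in $\cM_m$ over which the last two terms have arbitrarily small sum. Hence $\|\xi\|^2\le C^2R^{1-2/p}\|S\|^2$. Let $R\to\infty$.
\end{proof}

In the next two statements $\cN=\cM$. Composition on the left with $\beta_w$ or $J$ is unitary, so $\cE$ acts boundedly on $\cH_m$. We have $\eta_m(T^*)=[T]$ for $T\in\cE$. The map $b\mapsto[r_b]$ extends to an isometry $j:L_2(\cM)\to\cH_m$. It intertwines left multiplication with $\rho$, and right multiplication with $r$. Put
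\[
\cC_m=\{\xi\in\cH_m^\circ:\ \lambda(a)\xi=\ell(a)\xi\ \text{ for all }a\in\cM_1\}.
\]

\begin{lem}\label{modular}
We have $\cC_m\subset\cH_m(\rho,r)$. If $m$ is finite and $\xi\in\cC_m$, then $\xi-jj^*\xi$ is orthogonal to $\eta_m(S')$ for all $S'\in\cL(L_p(\cM))$.
\end{lem}

\begin{proof}
For $\xi,\xi'\in\cC_m$, the normal functional $a\mapsto\langle\ell(a)\xi,\xi'\rangle$ is $\cM_1$-central. By Lemma \ref{eigen} it equals $\tau(a)\langle\xi,\xi'\rangle$. Hence the closed span of $\ell(\cM)\cC_m$ is $L_2(\cM)\otimes\cC_m$. Here $\ell$ and $\lambda|_{\cM_1}$ act on the first factor, while $\rho$ and $r$ act on the second.

When two $II_1$ factors act on different tensor factors, no nonzero subbimodule is finite over either of them. So $\cC_m$ is orthogonal to $\cH_m(\lambda,r)$ and to $\cH_m(\rho,\ell)$. By Lemma \ref{atomic},
\[
\cC_m\subset\cH_m(\lambda,\ell)\cap\cH_m(\rho,r).
\]
Apply Lemma \ref{central}(1) to the projections of $\xi\in\cC_m$ onto the finite subbimodules for $(\lambda,\ell)$. We obtain $\lambda(a)\xi=\ell(a)\xi$ for all $a\in\cM_m$.

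Now let $m$ be finite. For $S\in\cO(\cM)$, put
\[
b=j^*[S],\qquad S_k=\sum_h\mu_{m,k}(h)\,\ell_{u_h}^*S\ell_{u_h}.
\]
By the previous paragraph, $\|[S_k]-\xi\|\le\|[S]-\xi\|$. For $g\in G_m$ and $a\in\cM$,
\[
\langle S_ku_g,u_ga\rangle=\sum_h(\mu_{m,k}*\delta_g)(h)\langle r_a^*Su_h,u_h\rangle\longrightarrow\phi_m(r_a^*S)=\langle b,a\rangle .
\]
Thus $S_ku_g\to u_gb$ weakly in $L_2(\cM)$. The limit defining $\phi_m$ is uniform on bounded sets, so we may interchange limits:
\[
\lim_k\phi_m(S'S_k)=\lim_i\sum_g\mu_{m,i}(g)\langle S'(u_gb),u_g\rangle=\langle jb,\eta_m(S')\rangle .
\]
The last equality is the definition when $b\in\cM$, and it extends by $L_2$-continuity. Hence
\[
|\langle jj^*[S]-\xi,\eta_m(S')\rangle|\le\|S'\|\,\|[S]-\xi\| .
\]
Let $[S]\to\xi$.
\end{proof}

\begin{prop}\label{elementary}
For every $S'\in\cL(L_p(\cM))$, the vector $\eta_\infty(S')$ lies in the closure of $[\cE]$ in $\cH_\infty$.
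\end{prop}

\begin{proof}
Let $\mathcal Z$ be the orthogonal complement of all the vectors $\eta_\infty(S')$. It is orthogonal to $[\cE]$, and $\mathcal D=\overline{[\cE]}\oplus\mathcal Z$ is invariant under the action of $\cE$. It suffices to prove that $\cH_\infty^\circ\subset\mathcal D$.

By Proposition \ref{rigid}, $\cH_\infty(\lambda,\ell)$ is the closed span of the spaces $\ell(\cM)\beta_w\cC_\infty$. Also $\cH_\infty(\lambda,r)=J\cH_\infty(\lambda,\ell)$. By Lemma \ref{atomic}, we need only show that $\cC_\infty\subset\mathcal D$.

The space $\cC_\infty$ is invariant under $\rho$ and $r$. By Lemma \ref{modular} it is spanned by finite subbimodules for these actions. Using Proposition \ref{rigid} again, we are reduced to a vector $\xi\in\cC_\infty$ with
\begin{equation}\label{right}
\rho(a)\xi=r(\beta_w(a))\xi,\qquad a\in\cM_1 .
\end{equation}

Regard $\cH_\infty$ as a subspace of the ultraproduct of the $\cH_m$, and write $\xi=(\xi_m)$. This vector is fixed by the commuting representations $\ell(u_g)\lambda(u_g)^*$ and $\rho(u_g)r(\beta_w(u_g))^*$ of $G_1$. By Corollary \ref{T}, we may choose every $\xi_m$ to be fixed by both. That is, $\xi_m\in\cC_m$ and $\xi_m$ satisfies \eqref{right}.

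Then $b_m=j^*\xi_m$ satisfies $ab_m=b_m\beta_w(a)$ for $a\in\cM_1$. By Lemma \ref{eigen}, all $b_m$ lie in one subspace of $\cM$ of dimension at most one. So they converge along $\omega$ to some $b\in\cM$. Lemma \ref{modular} now gives $\xi-[r_b]\in\mathcal Z$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{trace}]
By taking adjoints, we may assume that $p<2$. By Lemma \ref{centralizer}, the action of $\cE$ on $\overline{[\cE]}$ generates a finite von Neumann algebra $\cW$. Its trace satisfies $\tr(T)=\phi(T)$ for $T\in\cE$, and $\overline{[\cE]}=L_2(\cW)$.

By Proposition \ref{elementary}, we can define $\sigma(S)=\eta_\infty(S)^*\in L_2(\cW)$ for every $S\in\cL(L_p(\cM))$. For $T\in\cE$ we have
\[
\phi(TS)=\phi(ST)=\tr(\sigma(S)T),\qquad \sigma(TS)=T\sigma(S).
\]
If $S\in\cO(\cM)$, the first identity shows that $\sigma(S)$ is the projection of $[S]$ onto $L_2(\cW)$. Hence, for any $S'\in\cL(L_p(\cM))$,
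\begin{equation}\label{product}
\phi(S'S)=\langle[S],\eta_\infty(S')\rangle=\tr\big(\sigma(S')\sigma(S)\big).
\end{equation}

For arbitrary $S$, apply Lemma \ref{cut} to $S|_{L_2(\cM)}$. The operators $S_\delta=\ell_{q_\delta^\perp}r_{q_\delta^\perp}S$ belong to $\cO(\cM)$, and $\phi(S'S_\delta)\to\phi(S'S)$ by \eqref{cont}. The projection $\ell_{q_\delta^\perp}r_{q_\delta^\perp}$ has trace at least $(1-\delta)^2$ in $\cW$, so $\sigma(S_\delta)\to\sigma(S)$. Thus the outer terms of \eqref{product} agree for all $S$ and $S'$. In particular, $\phi$ is a trace.

Replacing $S'$ by $TS'$, $T\in\cE$, gives $\sigma(S'S)=\sigma(S')\sigma(S)$. If $P$ is a bounded projection on $L_p(\cM)^n$, then $X=[\sigma(P_{ij})]$ is therefore an idempotent in $L_2(M_n(\cW))$. Its left support $e$ satisfies $eX=X$ and $Xe=e$. So
\[
\sum_i\phi(P_{ii})=(\Tr\otimes\tr)(X)=(\Tr\otimes\tr)(e)\ge0 .\qedhere
\]
\end{proof}

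\begin{proof}[Proof of Theorem \ref{main}]
If a Banach space $X$ is isomorphic to the range of a bounded projection $P$ on some $L_p(\cM)^n$, put $\Dim X=\sum_i\phi(P_{ii})$. Projections with isomorphic ranges have the form $S'S$ and $SS'$, so this is well defined. By Theorem \ref{trace}, $\Dim$ is additive and nonnegative, hence monotone under complemented embeddings. For a projection $e\in M_n(\cM)$ of trace $t$,
\[
\Dim eL_p(\cM)^n=t,\qquad \Dim L_p(\cM^t)=\sum_{i,j}\tau(e_{ii})\tau(e_{jj})=t^2 .
\]

For $s\le t$, the factor $\cM^s$ is a corner of $\cM^t$. So (1) and the first assertion of (2) follow. A properly infinite algebra contains isometries $v_1,v_2$ with $v_1v_1^*+v_2v_2^*=1$. The map $x\mapsto(v_1^*x,v_2^*x)$ shows that its $L_p$-space, and every symmetric space over it, is isomorphic to its square. This completes (2). It also shows that the factor $\cN$ in (3) is finite, and therefore of type $II_1$.

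To prove (3), we may assume by duality that $p<2$. The space $L_p(\cM)$ is complemented in a finite power of $L_p(\cM^t)$. So for some $n$ there are bounded operators $S:L_p(\cM)\to L_p(M_n(\cN))$ and $S'$ with $S'S=\mathrm{id}$. By Lemma \ref{cut} and \eqref{cont}, $\phi(S'S_\delta)\to1$. Hence $\eta_\infty(S')\ne0$.

Lemma \ref{atomic}, with target $M_n(\cN)$, now gives a nonzero bimodule which is finite over $M_n(\cN)$. Since $\cM\cong\cM^{\rm op}$, we obtain a unital inclusion $\cM\subset\cQ$, where $\cQ$ is an amplification of $\cN$. The space $L_p(\cQ)$ is complemented in a finite power of $L_p(\cN)$, so $\Dim L_p(\cQ)$ is defined.

This inclusion has finite index. Indeed, let $\mathsf E:\cQ\to\cM$ be the expectation and let $x_1,\dots,x_l\in\cQ$. Put
\[
h=[\mathsf E(x_i^*x_j)],\qquad e=1_{[\varepsilon,\infty)}(h),\qquad U=(x_1,\dots,x_l)h^{-1/2}e .
\]
The map $\xi\mapsto U\xi$ from $eL_p(\cM)^l$ to $L_p(\cQ)$ has the bounded left inverse $y\mapsto\mathsf E(U^*y)$. So $(\Tr\otimes\tau)(e)\le\Dim L_p(\cQ)$. As $\varepsilon\to0$, the left side tends to the dimension of the right $\cM$-module generated by the $x_i$. Thus $[\cQ:\cM]\le\Dim L_p(\cQ)$.

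Cutting by a minimal projection of $\cM'\cap\cQ$, we may assume that $\cM'\cap\cQ=\mathbb C$. Every $\xi\in L_2(\cQ)$ with $a\xi=\xi\beta_w(a)$ for all $a\in\cM$ is then a multiple of a unitary. So the elements $w$ admitting a nonzero such $\xi$ form a group $\Delta\supset\Lambda$.

By Lemma \ref{eigen}, $\mathsf E(\xi)=0$ if $w\notin\Lambda$. Hence different cosets in $\Delta/\Lambda$ give orthogonal copies of $L_2(\cM)$, and $\Delta/\Lambda$ is finite. By Lemma \ref{ring}, $\Delta=\Lambda$. For $w\in\Lambda$, the element $\xi u_w$ commutes with $\cM$, so $\xi\in\cM$. Proposition \ref{rigid} gives $\cQ=\cM$.

Therefore $\cN\cong\cM^s$ for some $s>0$, and $s=t$ by (1).
\end{proof}

\begin{rmk}
In Theorem \ref{main}(3), the algebra $\cN$ must be assumed to be a factor. The space $L_p(\cR)$ is complemented in $L_p(\cM)$ and is isomorphic to its square, so $L_p(\cM\oplus\cR)\approx L_p(\cM)$.
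\end{rmk}

\appendix

\section{Band matrices and partitions of unity}\label{app}

The second half of the following proof adapts the known factorization of band matrices with banded inverses into block diagonal ones \cite{Str}.

\begin{proof}[Proof of Lemma \ref{ring}]
The ring $B$ acts on $Y=\bigoplus_\Z\F_2^3$. Let $Y_I$ be the subspace supported on a finite interval $I$.

Suppose that $w'w=1$ and $e=1-ww'\ne0$. A nonzero column of $e$ recurs with bounded gaps, and $w'e=0$. Hence $\dim(Y_I\cap\ker w')\ge c|I|$ for some $c>0$ and all long $I$. Choose $I'\supset I$ with $wY_I\subset Y_{I'}$ and $|I'|=|I|+O(1)$. Then $w'Y_{I'}\supset Y_I$, so $3|I'|\ge(3+c)|I|$. This is impossible for long $I$.

Let $P_n$ be the projection onto the coordinates $\ge n$. For $w\in B^\times$, the Fredholm index of $P_nwP_n$ on $P_nY$ is independent of $n$ and defines a homomorphism $B^\times\to\Z$. It vanishes on $\Lambda$, which is generated by involutions. It remains to show that every $w$ of index zero lies in $\Lambda$.

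Let $w$ and $w^{-1}$ have entries in $A_d$, $d\ge1$. The idempotents $wP_nw^{-1}$ and $P_n$ differ only in the diagonal block $[n-2d,n+2d]$. Up to sign, the difference of their ranks on this block is the index of $w$. So $wP_nw^{-1}=c_nP_nc_n^{-1}$, where $c_n$ is invertible and equals the identity outside this block. We can choose $c_n$ to depend only on the letters $\mathsf f_i$ within a bounded distance of $n$.

Let $n$ run through the occurrences of a subword whose gaps exceed $10d$, and put $c=\prod_nc_n\in B^\times$. Then $c^{-1}w$ commutes with all these $P_n$, and $c$ commutes with all the $P_{n-2d}$. So both are block diagonal, with blocks of bounded size determined by the nearby letters.

Each of them therefore lies in $GL_3(F)$ for a unital subring $F\subset A$ which is a finite direct sum of matrix algebras $M_h(\F_2)$. This group is a product of groups $SL_{3h}(\F_2)$ and is generated by the $E_{ij}(F)$. Hence $w\in\Lambda$.
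\end{proof}

The last lemma uses Popa's method of successive refinements \cite{P81}.

\begin{lem}\label{pinch}
Let $\cP$ be a $II_1$ factor and $(\cN,\tau)$ a finite von Neumann algebra. Let $K$ be a $\cP$-$\cN$-bimodule with no nonzero subbimodule finite over $\cN$. Given $\xi\in K$ and $R,\varepsilon>0$, there is a finite partition of unity $(e_i)$ in $\cP$ such that
\[
\sum_i\|e_i\xi q_i\|^2<\varepsilon
\]
for all projections $q_i\in\cN$ with $\tau(q_i)\le R\tau(e_i)$.
\end{lem}

\begin{proof}
The map $\xi\mapsto\sum_ie_i\xi q_i$ is an orthogonal projection. By density, we may therefore assume that $L:L_2(\cN)\to K$, $La=\xi a$, is bounded. Let $\mathcal B$ be the commutant of the right action, with its canonical trace $\Tr$, and put $h=LL^*\in L_2(\mathcal B)$. Then $\|e_i\xi q_i\|^2=\tau(q_iL^*e_iL)$ and $\|L^*e_iL\|_2=\|e_ihe_i\|_2$. By the Cauchy--Schwarz inequality,
\[
\sum_i\|e_i\xi q_i\|^2\le R^{1/2}\Big(\sum_i\|e_ihe_i\|_2^2\Big)^{1/2}.
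\]
It suffices to show that any partition can be refined so as to multiply the last sum by at most $3/4$.

Let $e\in\cP$ be a projection with $h'=ehe\ne0$. By hypothesis, $\cP'\cap\mathcal B$ has no nonzero projection of finite trace. Since $\cP$ is a $II_1$ factor, neither does $(e\cP e)'\cap e\mathcal Be=e(\cP'\cap\mathcal B)$. So the element of least norm in the closed convex hull of the conjugates of $h'$ by unitaries of $e\cP e$ is zero.

Hence some unitary $u\in e\cP e$ with finite spectrum satisfies $\|uh'u^*-h'\|_2\ge\|h'\|_2$. Let $f_j$ be its spectral projections, and put $h''=\sum_jf_jh'f_j$. Since $u$ commutes with $h''$, we get $\|h'\|_2\le2\|h'-h''\|_2$. Thus $\|h''\|_2^2\le\frac34\|h'\|_2^2$, as required.
\end{proof}

\end{document}
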